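# The membership and generation problems for $\mathsf{Aut}(F_n)$ and $\mathsf{Out}(F_n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *membership problem* for a subgroup $H$ of a finitely generated group $G$ asks whether a given element of $G$ lies in $H$. The *generation problem* for $G$ asks whether a given finite set generates $G$. We show that $\mathsf{Aut}(F_2)$ and the braid group $B_4$ have finitely generated subgroups with unsolvable membership problem. This was the remaining case among automorphism groups of free groups and among braid groups. We also show that the generation problem is unsolvable in a finite index subgroup of $\mathsf{Aut}(F_2)$, and in $\mathsf{Aut}(F_n)$ and $\mathsf{Out}(F_n)$ for every $n\ge 3$.

## 1. Introduction

This paper is about two decision problems for automorphisms of the free group $F_n$ of rank $n$. Given $\phi_1,\dots,\phi_k$ in $\mathsf{Aut}(F_n)$ or $\mathsf{Out}(F_n)$, can one decide which elements belong to $\langle \phi_1,\dots,\phi_k\rangle$? Can one at least decide whether this subgroup is the whole group?

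Both problems are solvable in virtually free groups, and so in $\mathsf{Out}(F_2)$. Both are unsolvable in products of free groups. Mihailova [Mih] used fiber products to find a finitely generated subgroup of $F_2\times F_2$ with unsolvable membership problem, and Miller [Mil1] used them for the generation problem. Rips [R] showed how to pull such examples back to hyperbolic groups along surjections with finitely generated kernel; see also [BMS].

Unsolvability of membership passes to overgroups. It therefore holds in $\mathsf{Aut}(F_n)$ and $\mathsf{Out}(F_n)$ for $n\ge 3$, and in the braid groups $B_n$ for $n\ge5$, since all of these contain $F_2\times F_2$. For braid groups this argument goes back to Makanina [Mak].

The groups left over are $B_4$ and $\mathsf{Aut}(F_2)$. Dyer, Formanek and Grossman [DFG] identified $B_4$ modulo its center with an index two subgroup of $\mathsf{Aut}(F_2)$. Akimenkov [Ak] proved that $B_4$ does not contain $F_2\times F_2$. Dasbach and Mangum [DM] proved that it is not subgroup separable. Gray and Nyberg-Brodda [GN] found a finitely generated *submonoid* of $B_4$ with unsolvable membership problem, and left the problem for subgroups open.

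Our first theorem settles this case.

**Theorem 1.1.**

1. *Each of $\mathsf{Aut}(F_2)$ and $B_4$ has a finitely generated subgroup with unsolvable membership problem.*
2. *$\mathsf{Aut}(F_2)$ has a subgroup of index $144$ in which the generation problem is unsolvable.*

Thus subgroup membership is solvable in $\mathsf{Aut}(F_n)$ exactly when $n\le 1$, and in $B_n$ exactly when $n\le 3$.

Unsolvability of the generation problem has no formal reason to pass to overgroups, so the presence of $F_2\times F_2$ does not immediately answer our second question in higher rank.

**Theorem 1.2.** *For $n\ge 3$, the generation problem is unsolvable in $\mathsf{Out}(F_n)$, in $\mathsf{Aut}(F_n)$, and in each of their finite index subgroups.*

**Remark 1.3.** Theorem 1.2 follows from a general statement, Corollary 5.3. The generation problem is unsolvable in every finitely generated acylindrically hyperbolic group that contains $F_2\times F_2$.

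**Remark 1.4.** We do not know whether the generation problem is solvable in $\mathsf{Aut}(F_2)$ itself.

The logical structure of the proofs is laid out in Section 2. They rest on three observations.

- Although $B_4$ has no subgroup isomorphic to $F_2\times F_2$, it has a subgroup $\Gamma$ that maps onto $F_2\times F_2$. The kernel $K$ is not finitely generated, so Rips' method does not apply as it stands. It suffices, however, to find a finitely generated subgroup that contains $K$ and whose image is the graph of a surjective virtual endomorphism of $F_2$.

- $K$ is generated by elements $z_g$ indexed by $g\in F_2$. Up to a controlled error, a lift of $(\lambda,v)\in F_2\times F_2$ conjugates $z_g$ to $z_{\lambda g v^{-1}}$. If the virtual endomorphism shortens words, then finitely many lifts from its graph shorten every long index, error included. Contracting virtual endomorphisms come from the theory of self-similar groups [N]. The induction on length is in the spirit of the finite generation criterion of Bieri, Neumann and Strebel [BNS].

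- In higher rank, generators for the whole group can be conjugated by an element $q\in F_2\times F_2$ in such a way that they are recoverable only when $q$ belongs to Mihailova's subgroup. The proof is a ping-pong argument between a loxodromic element and an elliptic subgroup, of the kind used in [DGO] and [AD].

## 2. The reductions

Throughout, $F$ is the free group with basis $\{x,y\}$. Each theorem is reduced to a single proposition:
$$\text{Theorem 1.1}\Longleftarrow\text{Proposition 4.1},\qquad\qquad \text{Theorem 1.2}\Longleftarrow\text{Corollary 5.3}\Longleftarrow\text{Proposition 5.1}.$$

### 2.1. Theorem 1.1 $\Longleftarrow$ Proposition 4.1

In Section 3.3 we recall a group $\Gamma$ that is a subgroup of $B_4$ and also a finite index subgroup of $\mathsf{Aut}(F_2)$. Proposition 4.1 provides a surjection $\Theta:\Gamma\to F\times F$, an index three subgroup $D<F$, and a surjection $\pi:D\to F$, such that the full preimage of the graph of $\pi$ is finitely generated. Adding one generator for each relator of a finite presentation then gives the full preimage of a fiber product.

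### 2.2. Theorem 1.2 $\Longleftarrow$ Proposition 5.1

Suppose that $M<Q<G$ with $Q\cong F\times F$. Proposition 5.1 assigns to each $q\in Q$ a finite subset of $G$ that generates $G$ if and only if $q\in M$. We apply it with $M$ equal to Mihailova's subgroup.

## 3. Background

### 3.1. Standard notation

The reduced length of $g\in F$ is $|g|$, and $B(m)=\{g\in F:|g|\le m\}$. A *prefix* of $g\in F$ is an initial segment, possibly empty, of its reduced word.

Inputs to algorithms are words in a fixed finite generating set, and solvability does not depend on the choice of that set. We use the following observation several times.

**Lemma 3.1.** *Suppose that $G\to\bar G$ is a surjection of finitely generated groups with finitely generated kernel. If the generation problem is unsolvable in $\bar G$, then it is unsolvable in $G$.*

*Proof.* Lift a given finite subset of $\bar G$ and add a fixed finite generating set of the kernel. The result generates $G$ if and only if the original set generates $\bar G$. ∎

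### 3.2. Fiber products

The following is the two-generator form of the theorems of Novikov–Boone and Adian–Rabin; see [Mil2, Section 3].

**Theorem 3.2.**

1. *There is a finitely presented group $\langle x,y\mid r_1,\dots,r_k\rangle$ with unsolvable word problem.*
2. *No algorithm decides whether a finite presentation $\langle x,y\mid r_1,\dots,r_k\rangle$ presents the trivial group.*

**Notation 3.3.** For a surjection $\pi:D\to F$ and a finite presentation $R=\langle x,y\mid r_1,\dots,r_k\rangle$, let
$$\mathrm{Gr}(\pi)=\{(\lambda,\pi(\lambda)):\lambda\in D\},\qquad M(\pi,R)=\{(\lambda,v)\in D\times F:\pi(\lambda)=v\text{ in }R\}.$$

**Lemma 3.4** (Mihailova). *$M(\pi,R)$ is generated by $\mathrm{Gr}(\pi)$ and $(1,r_1),\dots,(1,r_k)$. It contains $(1,w)$ if and only if $w=1$ in $R$. It equals $D\times F$ if and only if $R$ is trivial.*

*Proof.* Since $\pi$ is onto, the conjugates of $(1,r_i)$ by elements of $\mathrm{Gr}(\pi)$ include $(1,gr_ig^{-1})$ for all $g\in F$. The listed elements therefore generate a group containing $(1,w)$ for every $w$ that is trivial in $R$. Each $(\lambda,v)\in M(\pi,R)$ is the product of $(\lambda,\pi(\lambda))$ and such an element. This proves the first statement. The other two are immediate from the definition. ∎

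### 3.3. The group $\Gamma$

We use standard facts about the pure braid groups $P_n<B_n$; see [B, Chapter 1].

Forgetting the last strand gives a splitting $P_4=N\rtimes P_3$, where $N$ is free of rank three and $P_3$ acts on $N$ by Artin's representation. Name the standard ordered basis of $N$ as $(x,z,y)$, and identify $F$ with $\langle x,y\rangle<N$. There are $\tau_i\in\{\sigma_i^2,\sigma_i^{-2}\}$, the sign depending on one's conventions, whose conjugation actions on $N$ are as follows:

- $\tau_1$ fixes $y$, and acts on $\langle x,z\rangle$ by $c\mapsto (xz)^{-1}c\,(xz)$.
- $\tau_2$ fixes $x$, and acts on $\langle z,y\rangle$ by $c\mapsto (zy)^{-1}c\,(zy)$.

The group $P_3$ is the direct product of its center and the rank two free group $\langle\tau_1,\tau_2\rangle$. The center $Z$ of $B_4$ lies in $P_4$ and maps isomorphically onto the center of $P_3$. Define
$$\Gamma=N\rtimes\langle\tau_1,\tau_2\rangle<B_4 .$$
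Then $P_4=\Gamma\times Z$, so $\Gamma$ embeds in $B_4/Z$ with index $24$. By [DFG], $B_4/Z$ is isomorphic to a subgroup of index two in $\mathsf{Aut}(F_2)$. Thus $\Gamma$ is also a subgroup of index $48$ in $\mathsf{Aut}(F_2)$.

Let $a=(xz)\tau_1$ and $b=(zy)\tau_2$. They project to a basis of $\Gamma/N$, so $\Gamma=N\rtimes\langle a,b\rangle$ and $\{a,b\}$ is a free basis of $\langle a,b\rangle$. The action on $N$ is
$$
\begin{aligned}
axa^{-1}&=x, & aza^{-1}&=z, & aya^{-1}&=(xz)\,y\,(xz)^{-1},\\
byb^{-1}&=y, & bzb^{-1}&=z, & bxb^{-1}&=(zy)\,x\,(zy)^{-1}.
\end{aligned}\tag{3.1}
$$
Section 4 uses only this description of $\Gamma$.

### 3.4. Acylindrically hyperbolic groups

We refer to [O] and [DGO] for definitions, and record the results that we need.

**(A1)** A group $G$ is acylindrically hyperbolic if and only if it has a generating set $X$, possibly infinite, such that $\mathrm{Cay}(G,X)$ is hyperbolic and the action of $G$ on it is acylindrical and non-elementary [O, Theorem 1.2]. For such an action, a subgroup with no loxodromic element has bounded orbits [O, Theorem 1.1]. Each loxodromic $h$ lies in a unique maximal virtually cyclic subgroup $E(h)$, which contains the centralizer of $h$ [DGO, Section 6].

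**(A2)** An acylindrically hyperbolic group has a unique maximal finite normal subgroup. The quotient by it is acylindrically hyperbolic and has no non-trivial finite normal subgroup [DGO, Theorem 6.14], [H, Section 5].

**(A3)** Suppose that $X$ is as in (A1) and that $G$ has no non-trivial finite normal subgroup. Then there are arbitrarily many pairwise non-commensurable loxodromic elements $h$ with $E(h)=\langle h\rangle$ [H, Lemma 5.6]. For each of them, $\langle h\rangle$ is hyperbolically embedded in $(G,X')$ for some $X'\supset X$ [H, Section 3], [AMS, Section 3].

**(A4)** Suppose that $L$ is hyperbolically embedded in $(G,X')$, with relative metric $\hat d$ on $L$. Balls for $\hat d$ are finite. By [DGO, Lemma 4.21] there is a constant $C$ with the following property. Let $W$ be a word whose letters alternate between elements $l\in L$ with $\hat d(1,l)>C$ and elements of $X'$ that do not lie in $L$. Then $W$ labels a $(4,1)$-quasi-geodesic in $\mathrm{Cay}(G,X'\sqcup L)$. In particular, if $W$ has at least two letters, then $W\ne1$ in $G$.

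Finally, $\mathsf{Out}(F_n)$ is acylindrically hyperbolic for $n\ge3$, by [BF] and [O, Theorem 1.2]. Finite index subgroups of acylindrically hyperbolic groups are acylindrically hyperbolic.

## 4. Rank two

**Proposition 4.1.** *There are a surjection $\Theta:\Gamma\to F\times F$, a subgroup $D<F$ of index three, and a surjection $\pi:D\to F$ such that $\Theta^{-1}(\mathrm{Gr}(\pi))$ is finitely generated.*

Before proving the proposition, we use it to prove Theorem 1.1.

*Proof of Theorem 1.1 (assuming Proposition 4.1).* Fix a finite generating set $\Sigma$ for $\Theta^{-1}(\mathrm{Gr}(\pi))$. Fix a homomorphism $\rho:F\to\Gamma$ with $\Theta\rho(w)=(1,w)$; it exists because $F$ is free. For $R=\langle x,y\mid r_1,\dots,r_k\rangle$, let
$$H_R=\langle \Sigma,\rho(r_1),\dots,\rho(r_k)\rangle .$$
This group contains $\mathrm{Ker}(\Theta)$, and by Lemma 3.4 its image is $M(\pi,R)$. Hence
$$H_R=\Theta^{-1}(M(\pi,R)).$$

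In particular, $\rho(w)\in H_R$ if and only if $w=1$ in $R$. If $R$ is as in Theorem 3.2(1), then membership in $H_R$ is unsolvable in $\Gamma$. It is therefore unsolvable in the overgroups $B_4$ and $\mathsf{Aut}(F_2)$. This proves (1).

Let $\Gamma_0=\Theta^{-1}(D\times F)$. It has index $3$ in $\Gamma$ and index $144$ in $\mathsf{Aut}(F_2)$. It contains $\Sigma$ and $\rho(F)$, so the displayed generators of $H_R$ can be computed from $R$ as words in a fixed generating set of $\Gamma_0$. By Lemma 3.4, $H_R=\Gamma_0$ if and only if $R$ is trivial. Item (2) now follows from Theorem 3.2(2). ∎

The remainder of this section proves Proposition 4.1.

### 4.1. The homomorphism $\Theta$

**Notation 4.2.** Let $e\mapsto\bar e$ be the retraction $N\to F$ that kills $z$, and let $K$ be its kernel. Let $\delta:F\to\langle a,b\rangle$ be the isomorphism with $\delta(x)=a$ and $\delta(y)=b$. Each element of $\Gamma$ is uniquely of the form $e\,\delta(v)$ with $e\in N$ and $v\in F$. Define
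$$\Theta(e\,\delta(v))=(\bar e\,v,\;v).$$

**Lemma 4.3.** *$\Theta$ is a surjective homomorphism with kernel $K$. For $\lambda,v\in F$, the element*
$$\gamma(\lambda,v):=(\lambda v^{-1})\,\delta(v)$$
*satisfies $\Theta(\gamma(\lambda,v))=(\lambda,v)$.*

*Proof.* Setting $z=1$ in (3.1) shows that $a$ and $b$ induce conjugation by $x$ and by $y$ on $N/K=F$. Therefore
$$\overline{\delta(v)\,e\,\delta(v)^{-1}}=v\,\bar e\,v^{-1}\tag{4.1}$$
for all $v\in F$ and $e\in N$. The product of $e\,\delta(v)$ and $e'\delta(v')$ is $e\cdot\delta(v)e'\delta(v)^{-1}\cdot\delta(vv')$. By (4.1), its image is $(\bar e\,v\,\bar e'v',\,vv')$, which is the product of the two images. The remaining assertions follow directly from the formula for $\Theta$. ∎

### 4.2. Traces

**Definition 4.4.** For $g\in F$ let $z_g=gzg^{-1}$, and for $r\ge0$ let
$$K_r=\langle z_g:|g|\le r\rangle .$$
The *trace* of a word $W$ in $\{x,y,z\}^{\pm1}$, not necessarily reduced, is
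$$\mathrm{Tr}(W)=\{\bar V: V\text{ is an initial segment of }W\}\subset F .$$
The empty segment and $W$ itself are included.

**Lemma 4.5.** *If $W$ represents an element of $K$ and $\mathrm{Tr}(W)\subset B(r)$, then $W$ represents an element of $K_r$. In particular, $K=\bigcup_rK_r$.*

*Proof.* Write $W=g_0z^{\epsilon_1}g_1\cdots z^{\epsilon_k}g_k$, where the $g_i$ are words in $\{x,y\}^{\pm1}$. Let $h_i=g_0\cdots g_{i-1}\in\mathrm{Tr}(W)$. In $N$ we have
$$W=z_{h_1}^{\epsilon_1}\cdots z_{h_k}^{\epsilon_k}\,\bar W,$$
and $\bar W=1$. ∎

**Example 4.6.** Conjugation by $a$ does not simply permute the $z_g$. By (3.1),
$$a\,z_y\,a^{-1}=xz\,y\,z^{-1}x^{-1}\,z\,xz\,y^{-1}z^{-1}x^{-1}=\big(z_xz_{xy}^{-1}\big)\;z_{xyx^{-1}}\;\big(z_xz_{xy}^{-1}\big)^{-1}.$$
The middle term is the one predicted by $\Theta(a)=(x,x)$. The other terms are the error, and their indices lie in $x\cdot\{1,y\}$. The next lemma bounds the error in general.

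**Lemma 4.7.** *For every $v\in F$ and every word $W$, the element $\delta(v)W\delta(v)^{-1}$ is represented by a word $W'$ with*
$$\mathrm{Tr}(W')\subset v\cdot\mathrm{Tr}(W)\cdot B(|v|).$$

*Proof.* Suppose first that $v\in\{x,y\}^{\pm1}$. By (3.1), conjugation by $\delta(v)$ either fixes a letter $c$ or sends it to $wcw^{-1}$. Here $w=xz,\ z^{-1}x^{-1},\ zy$ or $y^{-1}z^{-1}$, according as $v=x,\ x^{-1},\ y$ or $y^{-1}$. In every case $w$ consists of the letter $v$ and one letter $z^{\pm1}$. Let $W'$ be obtained from $W$ by making these substitutions, without reducing.

Consider a letter $c$ of $W$. Let $g$ and $g'=g\bar c$ be the images in $F$ of the initial segments of $W$ that end just before and just after $c$. By (4.1), the corresponding initial segments of $W'$ have images $vgv^{-1}$ and $vg'v^{-1}$.

If $c$ is fixed, there are no initial segments between these two. If $c$ is replaced by $wcw^{-1}$, then the intermediate initial segments have images in
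$$\{\,vgv^{-1},\ vg,\ vg',\ vg'v^{-1}\,\}.$$
In both cases all of these images lie in $v\cdot\mathrm{Tr}(W)\cdot B(1)$. This proves the lemma when $|v|=1$.

In general, write $v=v_1v_2$ as a reduced product with $|v_1|=1$. Apply the inductive hypothesis to $v_2$, and then the case just proved to $v_1$. The resulting word has trace in
$$v_1\cdot\big(v_2\cdot\mathrm{Tr}(W)\cdot B(|v_2|)\big)\cdot B(1)= v\cdot\mathrm{Tr}(W)\cdot B(|v|).\qquad\blacksquare$$

**Corollary 4.8.** *Let $\lambda,v,g\in F$ and let*
$$r=|v|+\max\{|\lambda g'|: g'\text{ is a prefix of }g\}.$$
*Then $\gamma(\lambda,v)\,z_g\,\gamma(\lambda,v)^{-1}\in K_r$.*

*Proof.* The trace of the word $gzg^{-1}$ is the set $\mathrm{Pre}(g)$ of prefixes of $g$. By Lemma 4.7, $\delta(v)z_g\delta(v)^{-1}$ is represented by a word $W'$ with
$$\mathrm{Tr}(W')\subset v\cdot\mathrm{Pre}(g)\cdot B(|v|),$$
and $\bar W'=1$ by (4.1).

Let $u$ be the reduced word for $\lambda v^{-1}$. The element in question is represented by $uW'u^{-1}$, and
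$$\mathrm{Tr}(uW'u^{-1})\subset \mathrm{Pre}(u)\ \cup\ \lambda\cdot\mathrm{Pre}(g)\cdot B(|v|).$$
The second set on the right lies in $B(r)$ by the definition of $r$. So does the first, because $|u|\le|\lambda|+|v|$ and the empty word is a prefix of $g$. Lemma 4.5 completes the proof. ∎

### 4.3. A contracting virtual endomorphism

**Definition 4.9.** Let $D$ be the kernel of the homomorphism $F\to\mathbb Z/3$ that sends both $x$ and $y$ to $1$. The corresponding cover $Y$ of the rose has vertex set $\mathbb Z/3$. For each $i$ it has one $x$-edge and one $y$-edge from $i$ to $i+1$.

Assign weights in $F$ to the edges of $Y$ as follows:

- the $x$-edge from $0$ to $1$ has weight $x$;
- the $x$-edge from $1$ to $2$ has weight $y$;
- the other four edges have weight $1$.

Reversing an edge inverts its weight. The weight of an edge path is the product, in order, of the weights of its edges. Each $\lambda\in D$ spells a closed path in $Y$ based at $0$, and we let $\pi(\lambda)$ be its weight. This defines a homomorphism $\pi:D\to F$.

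**Lemma 4.10.**

1. *$\pi$ is surjective.*
2. *The finite set $\Lambda=D\cap B(7)$ generates $D$.*
3. *For each $p\in F$ with $|p|=6$ there is $\lambda\in\Lambda$ such that $|\lambda p|\le1$ and $|\pi(\lambda)|\le4$.*

*Proof.* We have $\pi(xy^{-1})=x$ and $\pi(yxy^{-2})=y$, which proves (1). The Schreier generators for the transversal $\{1,y,y^{-1}\}$ have length at most three, which proves (2).

For (3), choose $j\in\{-1,0,1\}$ so that $py^{-j}\in D$, and let $\lambda=y^jp^{-1}$. Then $\lambda\in\Lambda$ and $\lambda p=y^j$.

All $y$-edges have weight $1$, so $\pi(\lambda)^{-1}$ is the weight of the path that starts at $0$ and spells $p$. This path is immersed because $p$ is reduced. The two edges with non-trivial weight form an embedded arc of length two, and an immersed path in such an arc has at most two edges. Hence at least one of any three consecutive edges of our path has weight $1$. At most four of its six edges therefore contribute a letter to its weight. ∎

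### 4.4. Proof of Proposition 4.1

Let $\Theta$, $D$ and $\pi$ be as above. Write $\gamma_\lambda=\gamma(\lambda,\pi(\lambda))$, and define the finitely generated group
$$H=\big\langle\, z_g\ \ (|g|\le 11),\quad \gamma_\lambda\ \ (\lambda\in\Lambda)\,\big\rangle .$$
Lemmas 4.3 and 4.10(2) give $\Theta(H)=\mathrm{Gr}(\pi)$. To conclude that $H=\Theta^{-1}(\mathrm{Gr}(\pi))$, it remains to show that $K<H$. By Lemma 4.5 it suffices to prove that $K_\ell<H$ for all $\ell$.

This holds for $\ell\le11$ by construction. Suppose that $\ell\ge12$, that $K_{\ell-1}<H$, and that $|g|=\ell$. Let $p$ be the prefix of $g$ of length six, and choose $\lambda$ as in Lemma 4.10(3).

For any prefix $g'$ of $g$, one of $p$ and $g'$ is a prefix of the other. Thus
$$|p^{-1}g'|\le\max\{6,\ \ell-6\}=\ell-6,$$
and so
$$|\lambda g'|\le|\lambda p|+|p^{-1}g'|\le\ell-5 .$$
Since $|\pi(\lambda)|\le4$, Corollary 4.8 gives
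$$\gamma_\lambda\,z_g\,\gamma_\lambda^{-1}\in K_{\ell-1}<H .$$
As $\gamma_\lambda\in H$, we conclude that $z_g\in H$. This completes the induction and the proof of Proposition 4.1. ∎

## 5. Higher rank

**Proposition 5.1.** *Suppose that $G$ is a finitely generated acylindrically hyperbolic group with no non-trivial finite normal subgroup, and that $M<Q<G$ with $Q\cong F\times F$. Then there are $t,u_1,\dots,u_m\in G$ such that, for each $q\in Q$, the subgroup*
$$H(q)=\langle M,\ t,\ qu_1q^{-1},\dots,qu_mq^{-1}\rangle$$
*has the following properties.*

1. *If $q\in M$ then $H(q)=G$.*
2. *If $q\notin M$ then $H(q)\cap Q=M$. In particular, $H(q)\ne G$.*

### 5.1. Choosing $t$

Fix a generating set $S=\{s_1,\dots,s_m\}$ of $G$ with $1\notin S$, and let $\Omega=Q\cup S\cup S^{-1}$.

**Lemma 5.2.** *There is $t\in G$ such that*
$$t^{n_1}\omega_1t^{n_2}\omega_2\cdots t^{n_k}\omega_k\neq1$$
*whenever $k\ge1$, all $n_i$ are non-zero, all $\omega_i$ lie in $\Omega$, and $\omega_i\ne1$ for $i<k$.*

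*Proof.* Choose $X$ as in (A1). Every element of $F\times F$ has a centralizer that contains $\mathbb Z^2$, so no element of $Q$ is loxodromic. By (A1), $Q$ has bounded orbits, and so $\Omega$ is bounded in $\mathrm{Cay}(G,X)$. Adding a bounded set to $X$ changes the Cayley graph by an equivariant quasi-isometry. We may therefore assume that $\Omega\setminus\{1\}\subset X$.

Apply (A3) to obtain $m+1$ pairwise non-commensurable loxodromic elements $h$ with $E(h)=\langle h\rangle$. The cyclic groups that they generate pairwise intersect trivially, so one of them, say $\langle h\rangle$, contains no element of $S$. It meets $Q$ trivially because its non-trivial elements are loxodromic. Thus $\langle h\rangle\cap\Omega=\{1\}$.

By (A3), $\langle h\rangle$ is hyperbolically embedded in $(G,X')$ for some $X'\supset X$. Let $C$ be the constant of (A4). Only finitely many powers of $h$ are within $\hat d$-distance $C$ of $1$. Hence there is a power $t\ne1$ of $h$ with $\hat d(1,t^n)>C$ for all $n\ne0$.

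Regard each $t^{n_i}$ as a single letter, and omit $\omega_k$ if it is trivial. The product in the statement is then a word of the kind described in (A4). If it has at least two letters, it is non-trivial by (A4). Otherwise it equals $t^{n_1}\ne1$. ∎

### 5.2. Proof of Proposition 5.1

Let $t$ be as in Lemma 5.2, and define
$$u_i=t^i\,s_i\,t^i\qquad(1\le i\le m).$$
If $q\in M$, then $H(q)$ contains $t$ and each $u_i$, and hence each $s_i$. This proves (1).

Call an expression *alternating* if it has the form $t^{n_1}\omega_1\cdots\omega_{k-1}t^{n_k}$ with $k\ge1$, all $n_i\ne0$, and all $\omega_i\in\Omega\setminus\{1\}$. A non-trivial power of $t$ is alternating.

Every non-empty reduced word in $u_1,\dots,u_m$ also expands to an alternating expression. Indeed, consecutive letters $u_i^{\epsilon}u_j^{\epsilon'}$ contribute the power $t^{\epsilon i+\epsilon'j}$ between $s_i^\epsilon$ and $s_j^{\epsilon'}$. This exponent vanishes only if $i=j$ and $\epsilon'=-\epsilon$, which does not happen in a reduced word.

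Suppose now that $q\notin M$ and that $\eta\in H(q)\setminus M$. We must show that $\eta\notin Q$. Let $U$ be the abstract free group on $u_1,\dots,u_m$. The group $H(q)$ is the image of $M*\langle t\rangle*U$ under the homomorphism that sends $u_i$ to $qu_iq^{-1}$. A preimage of $\eta$ has a normal form
$$\mu_0\,c_1\,\mu_1\cdots c_k\,\mu_k,\qquad k\ge1,$$
in which:

- each $\mu_i$ lies in $M$;
- each $c_i$ is a non-trivial element of $\langle t\rangle$ or of $U$;
- $\mu_i\ne1$ whenever $0<i<k$ and $c_i,c_{i+1}$ belong to the same factor.

Absorbing the conjugating elements $q^{\pm1}$ into the $\mu_i$, we obtain
$$\eta=g_0\,c_1\,g_1\cdots c_k\,g_k$$
with each $g_i\in Q$, where each $c_i$ is now read as an alternating expression in $G$.

We claim that $g_i\ne1$ for $0<i<k$. If $c_i$ and $c_{i+1}$ belong to the same factor, then $g_i$ is $\mu_i$ or $q^{-1}\mu_iq$, and $\mu_i\ne1$. If they belong to different factors, then $g_i$ is $\mu_iq$ or $q^{-1}\mu_i$, which is non-trivial because $q\notin M$. This proves the claim.

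It follows that $c_1g_1\cdots g_{k-1}c_k$ is alternating. If $\eta$ were in $Q$, then $g_k\eta^{-1}g_0$ would lie in $Q\subset\Omega$, and the equation
$$c_1g_1\cdots g_{k-1}c_k\cdot(g_k\eta^{-1}g_0)=1$$
would contradict Lemma 5.2. This proves (2). ∎

### 5.3. Proof of Theorem 1.2

**Corollary 5.3.** *If a finitely generated acylindrically hyperbolic group $G$ contains $F\times F$, then the generation problem is unsolvable in $G$.*

*Proof.* Since $F\times F$ is torsion-free, it embeds in the quotient of $G$ by its maximal finite normal subgroup. By (A2) and Lemma 3.1, we may therefore assume that $G$ has no non-trivial finite normal subgroup.

Let $Q=F\times F<G$, let $R$ be as in Theorem 3.2(1), and let $M=M(\mathrm{id}_F,R)<Q$. By Lemma 3.4, $M$ is finitely generated. Fix, once and for all, words in the generators of $G$ that represent the generators of $Q$, the generators of $M$, and the elements $t,u_1,\dots,u_m$ of Proposition 5.1.

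Given a word $w\in F$, we can then write down a finite generating set for $H((1,w))$. By Proposition 5.1 and Lemma 3.4, this set generates $G$ if and only if $w=1$ in $R$. A solution to the generation problem in $G$ would thus solve the word problem in $R$. ∎

*Proof of Theorem 1.2.* Let $x_1,\dots,x_n$ be a basis for $F_n$. For $u,v\in\langle x_1,x_2\rangle$, let $\Phi_{u,v}$ be the automorphism that sends $x_3$ to $u^{-1}x_3v$ and fixes the other basis elements. The assignment $(u,v)\mapsto\Phi_{u,v}$ embeds $F\times F$ in $\mathsf{Aut}(F_n)$. An inner automorphism that fixes $x_1$ and $x_2$ is trivial, so this subgroup also embeds in $\mathsf{Out}(F_n)$.

Every finite index subgroup of $F\times F$ contains a copy of $F\times F$. Corollary 5.3 therefore applies to every finite index subgroup of $\mathsf{Out}(F_n)$.

A finite index subgroup of $\mathsf{Aut}(F_n)$ maps onto a finite index subgroup of $\mathsf{Out}(F_n)$. The kernel has finite index in $\mathsf{Inn}(F_n)\cong F_n$ and so is finitely generated. Lemma 3.1 completes the proof. ∎
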